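# Unstable homology classes of mapping class groups and their stabilizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how many handles must be added to a surface of genus $g$ with one boundary component in order to kill the unstable rational homology of its mapping class group $\Gamma_{g,1}$. We show that this number grows linearly with $g$. More precisely, the stabilization map $H_{2g-1}(\Gamma_{g,1})\to H_{2g-1}(\Gamma_{2g-1,1})$ is nonzero for every $g$, although the stable homology vanishes in odd degrees. It follows that $\Gamma_{g,1}$ has homology in every odd degree from $g$ to $2g-1$. We also show that the number of independent unstable classes with a lifetime linear in $g$ grows faster than any polynomial. The classes are detected by comparing two relations, both coming from Witten's $4$-spin class, which agree on smooth curves and differ on nodal ones.

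## 1. Introduction

Harer proved that the homology of the mapping class group $\Gamma_{g,1}$ of a surface of genus $g$ with one boundary component stabilizes as $g$ grows [Ha1]; the stable range includes all degrees $\le (2g-2)/3$ [Bo]. By the theorem of Madsen and Weiss [MW], the stable rational cohomology is the polynomial algebra on the classes $\kappa_1,\kappa_2,\dots$. Call a rational homology class of $\Gamma_{g,1}$ *unstable* if it maps to zero in $\Gamma_{G,1}$ for large $G$. In particular, all classes of odd degree are unstable.

The Euler characteristic shows that the moduli spaces of curves have far more homology than the $\kappa$ classes can detect [HZ]. Here we consider two questions about unstable classes: how long they can survive stabilization, and how low their degree can be.

For automorphism groups of free groups, the best-known unstable classes die as soon as the rank is raised by one [CV, CHKV]. As far as we know, it was open whether some fixed number of stabilizations kills all unstable classes of mapping class groups. We show that no such number exists. Our first result, Theorem 3.1, states that
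$$H_{2g-1}(\Gamma_{g,1};\mathbb Q)\longrightarrow H_{2g-1}(\Gamma_{2g-1,1};\mathbb Q)$$
is nonzero for all $g\ge1$. Hence the number of stabilizations needed in genus $g$ lies between $g$ and $5g-2$.

As for the degree, the families of non-tautological classes on $\mathcal M_g$ found with graph complexes lie in degrees close to $4g$ [CGP, PW]. For $\Gamma_{g,1}$, the results of Looijenga and Faber on the top of the tautological ring [Lo, Fa] give a class in degree $2g-1$, by the Gysin sequence. Theorem 3.1 gives classes in every odd degree down to $g$. For comparison, the secondary stability theorem of Galatius, Kupers and Randal-Williams [GKR] applies rationally up to degree about $4g/5$.

The idea of the proof is as follows. Pandharipande, Pixton and Zvonkine [PPZ] obtain tautological relations from Witten's $4$-spin class. We use one such relation for each critical value of the potential $(x^2-1)^2/4$. This potential has a hidden symmetry: its stationary phase expansions at the minima and at the maximum agree up to the sign of the variable. As a result, the two relations coincide on the space of smooth curves with a tangent vector, and their difference is a relation supported on the boundary. Such a relation is the residue of a class of odd degree. Since stabilization amounts to smoothing a node, this residue also tells us how the class restricts to smaller genus. We compute it, and detect it by a Hodge integral.

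Passing from boundary relations to classes on the interior is a standard use of Deligne's theory [De]; see, for example, [PT]. The symmetry is the zero-dimensional form of the relation between the double well and the anharmonic oscillator [SZ], and it is visible in the formulas of [PPZ].

Finally, we multiply the odd classes by polynomials in the $\kappa_r$. Theorem 4.1 shows that this yields at least $e^{c\sqrt g}$ independent unstable classes in any range of degrees $[\alpha g,\beta g]$ with $1<\alpha<\beta\le2$, all of which survive linearly many stabilizations.

### 1.1. Notation and conventions

Homology and cohomology have rational coefficients, and moduli spaces are regarded as stacks. For $g\le G$, we write $s\colon\Gamma_{g,1}\to\Gamma_{G,1}$ for the map extending a mapping class by the identity. Let
$$\pi\colon\vec{\mathcal M}_g\to\mathcal M_{g,1}$$
be the bundle of nonzero tangent vectors at the marked point. Its total space is a classifying space for $\Gamma_{g,1}$. Up to homotopy $\pi$ is a circle bundle, and $\pi_!$ denotes integration along its fiber.

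We use the Arbarello–Cornalba classes $\kappa_r$ on $\overline{\mathcal M}_{g,n}$ [AC], and give $\kappa_r$ *weight* $r$. The cotangent class $\psi$ vanishes on $\vec{\mathcal M}_g$. Thus $\pi^*\kappa_r$ is the usual Miller–Morita–Mumford class, which is preserved by $s^*$. For an inhomogeneous class $Z$ of even degree, $Z_k$ is its component in $H^{2k}$, and $\bar Z=\sum(-1)^kZ_k$.

For a power series $F(z)=\exp(\sum_{r\ge1}f_rz^r)$, put
$$K_F=\exp\Big(-\sum_{r\ge1}f_r\kappa_r\Big).$$
For any power series $F(z)=\sum F_dz^d$, put
$$\hat F(\zeta)=\sum_{d\ge0}\frac{F_d\,\zeta^{2d+1}}{(2d+1)!!},\qquad\text{so that}\qquad d(\widehat{zF})=\hat F\,\zeta\,d\zeta.\tag{1.1}$$
We set $(-1)!!=1$.

## 2. Odd classes from Witten's 4-spin class

### 2.1. The double well

Let $W(x)=(x^2-1)^2/4$. Its critical points are $j=-1,0,1$, and the second derivatives $\Delta_j=W''(j)$ are
$$\Delta_{\pm1}=2,\qquad\Delta_0=-1.$$
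For a polynomial $p$, let $I_j(p;z)=p(j)+O(z)$ be the asymptotic expansion of
$$\sqrt{\frac{\Delta_j}{2\pi z}}\int p(x)\,e^{-(W(x)-W(j))/z}\,dx.$$
The integral is over a small interval around $j$, and $z$ tends to zero with the sign of $\Delta_j$. Define
$$A(z)=\sum_{m\ge0}\frac{(4m-1)!!}{4^m\,m!}z^m,\qquad E(z)=\sum_{m\ge0}\frac{(4m+1)!!}{4^m\,m!}z^m.$$
Let $y=\zeta+O(\zeta^3)$ be the odd power series satisfying
$$\frac{\zeta^2}2=\frac{y^2}2-\frac{y^4}4,\qquad\text{so that}\qquad\zeta\,d\zeta=(y-y^3)\,dy.\tag{2.1}$$

**Lemma 2.2.** *We have $\hat A=y$ and $\hat E=y/(1-y^2)$. Moreover,*
$$I_{\pm1}(1;z)=A(z),\qquad I_{\pm1}(1-x^2;z)=zE(z),$$
$$I_0(1;z)=A(-z),\qquad I_0(x^2;z)=-zE(-z).$$

*Proof.* Suppose that a phase function has a minimum with value zero and second derivative $\Delta>0$, and write it as $\zeta^2/2$ with $dx/d\zeta>0$. The Gaussian moments of $\zeta$ are $\langle\zeta^{2d}\rangle=(2d-1)!!\,z^d$. Hence, if $F$ is the normalized expansion of the integral of $p$, then $\hat F$ is the odd part in $\zeta$ of a primitive of $\sqrt\Delta\,p(x)\,dx$.

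At $j=0$, replace $z$ by $-z$. The phase becomes $x^2/2-x^4/4$, and expanding $e^{x^4/4z}$ gives
$$I_0(1;-z)=A(z),\qquad I_0(x^2;-z)=zE(z).$$
In this case $x=y(\zeta)$. So $\hat A=y$ and $\widehat{zE}=y^3/3$. The formula for $\hat E$ follows from (1.1) and (2.1).

At $j=1$ we have $x(\pm\zeta)=x_\pm$, where $x_\pm=(1\pm\sqrt2\,\zeta)^{1/2}$. By (2.1),
$$x_+x_-=(1-2\zeta^2)^{1/2}=1-y^2.$$
Since $x_+^2+x_-^2=2$, the odd part of $\sqrt2\,x$ is $(x_+-x_-)/\sqrt2=y$. The odd part of $\sqrt2\,(x-x^3/3)$ is
$$y\Big(1-\frac{x_+^2+x_+x_-+x_-^2}3\Big)=\frac{y^3}3.$$
This proves the formulas at $j=1$. Those at $j=-1$ follow by symmetry. ∎

### 2.2. A relation supported on the boundary

Fix $1\le g<G$. Let $U\subset\overline{\mathcal M}_{G,1}$ be the open substack which is the union of $\mathcal M_{G,1}$ and the divisor
$$\iota\colon D=\mathcal M_{G-g,2}\times\mathcal M_{g,1}\hookrightarrow U.$$
On $D$, the marked point lies on the component of genus $G-g$. One or two primes will indicate classes from the first or second factor of $D$. In particular, $\psi'$ and $\psi''$ are the cotangent classes at the node.

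Let $e_l$ be the polynomial of degree $\le2$ with $e_l(j)=\delta_{lj}$ at the three critical points. Put $K_j=K_{I_j(1;z)}$ and
$$V_{ij}(z,w)=\frac{\Delta_i\delta_{ij}-\sum_l\Delta_l\,I_i(e_l;z)\,I_j(e_l;w)}{z+w}.$$
We recall the following case of the $r$-spin relations.

**Theorem 2.3** ([PPZ]; see also [Gi, Te]). *The $V_{ij}$ are power series. For a polynomial $p$ of degree $\le2$, the class*
$$\Omega(p)=\sum_i\Delta_i^{G-1}I_i(p;\psi)K_i+\iota_*\sum_{i,j}\Delta_i^{G-g-1}\Delta_j^{g-1}I_i(p;\psi)\,K_i'K_j''\,V_{ij}(\psi',\psi'')$$
*on $U$ has zero component in $H^{2k}(U)$ whenever $2k>G$.*

**Remark 2.4.** The class $\Omega(p)$ is the restriction to $U$ of Givental's sum over stable graphs for the $A_3$ singularity at the point $W$, written in the basis of idempotents $e_l$. By Teleman's theorem, that sum is a shift of Witten's $4$-spin class. With one marked point, the shifted class has complex degree at most $(2(G-1)+2)/4=G/2$. The normalizations in the literature differ by rescaling the metric and the variable $z$, and neither affects the vanishing. See Example 5.1 for a check of ours.

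From now on, put $K=K_A$, and define
$$Y=K\,E(\psi)\in H^*(\overline{\mathcal M}_{g,1}).$$
We use the same letter for its restriction to $\mathcal M_{g,1}$.

**Proposition 2.5.** *If $1\le g<G\le2k-1$, there is a class $\xi_k\in H^{2k-1}(\Gamma_{G,1})$ such that*
$$\pi_!(s^*\xi_k)=Y_{k-1}\in H^{2k-2}(\mathcal M_{g,1}).$$

*Proof.* Let $\vec U\to U$ be the bundle of nonzero tangent vectors at the marked point, and let $\vec D$ be the preimage of $D$. Then $\vec U\setminus\vec D=\vec{\mathcal M}_G$, and there is an exact sequence
$$H^{2k-1}(\vec{\mathcal M}_G)\xrightarrow{\ \mathrm{res}\ }H^{2k-2}(\vec D)\xrightarrow{\ \iota_*\ }H^{2k}(\vec U).\tag{2.6}$$
The residue is given by restricting to the normal circle bundle of $\vec D$ and integrating along its fiber.

Fix a two-pointed curve of genus $G-g$ with a nonzero tangent vector at the first point. This defines a map $\sigma\colon\mathcal M_{g,1}\to\vec D$. The normal bundle of $\vec D$ is the tensor product of the two tangent lines at the node, so its pullback under $\sigma$ is the tangent line at the marked point of $\mathcal M_{g,1}$. Thus the pullback of the normal circle bundle is homotopy equivalent to $\vec{\mathcal M}_g$. Its map to $\vec{\mathcal M}_G$ glues on a fixed surface, and so induces $s$ on fundamental groups, up to conjugacy. Therefore
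$$\pi_!(s^*\xi)=\pm\,\sigma^*\mathrm{res}(\xi)\tag{2.7}$$
for every $\xi$. It remains to find a suitable element of the kernel of $\iota_*$.

On $\vec U$ we have $\psi=0$, so $I_i(p;\psi)=p(i)$. By Lemma 2.2, the classes attached to the two minima are equal to $K$, and the class attached to the maximum is $\bar K$. Hence, on $\vec U$,
$$2^{-G}\,\Omega(x^2)=K+\iota_*\beta,\qquad(-1)^{G-1}\,\Omega(1-x^2)=\bar K+\iota_*\gamma,\tag{2.8}$$
where $\beta$ and $\gamma$ are given by the second sum in Theorem 2.3. Both classes in (2.8) vanish in degree $2k$. Eliminating $K$, we obtain
$$\iota_*\big(\beta_{k-1}-(-1)^k\gamma_{k-1}\big)=0.\tag{2.9}$$

We now apply $\sigma^*$. It sends $K_i'$ to $1$ and $\psi'$ to $0$, and we drop the double primes. We have
$$V_{ij}(0,\psi)=\Delta_i\,\frac{\delta_{ij}-I_j(e_i;\psi)}\psi .$$
Let $p$ be either $x^2=e_1+e_{-1}$ or $1-x^2=e_0$, and let $\Delta$ be $2$ or $-1$, respectively. Then the second sum in Theorem 2.3 pulls back to
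$$\Delta^{G-g}\sum_j\Delta_j^{g-1}K_j\,\frac{p(j)-I_j(p;\psi)}\psi.$$
Put $X=K\,(1-A(\psi))/\psi$. Substituting the series of Lemma 2.2 gives
$$\sigma^*\beta=X+Y+(-1)^{g-1}2^{-g}\,\bar Y,\qquad\sigma^*\gamma=-\bar X-\bar Y+(-1)^g2^g\,Y.\tag{2.10}$$
In degree $2k-2$ the bar is multiplication by $(-1)^{k-1}$. So
$$\sigma^*\big(\beta_{k-1}-(-1)^k\gamma_{k-1}\big)=(-1)^{g+k}\,(2^{-g}-2^g)\,Y_{k-1}.$$
The coefficient is nonzero, since $g\ge1$. The result follows from (2.6), (2.7) and (2.9), after rescaling. ∎

## 3. Stabilization maps

**Theorem 3.1.** *For every $g\ge1$, the map*
$$s_*\colon H_{2g-1}(\Gamma_{g,1})\to H_{2g-1}(\Gamma_{2g-1,1})$$
*is nonzero.*

Before giving the proof, we record two consequences. Let $\ell(g)$ be the least number such that all unstable classes of $\Gamma_{g,1}$ vanish in $\Gamma_{g+\ell(g),1}$.

**Corollary 3.2.**

(a) *We have $g\le\ell(g)\le5g-2$ for all $g\ge1$.*

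(b) *We have $H_d(\Gamma_{g,1})\ne0$ for every odd $d$ with $g\le d\le2g-1$.*

*Proof.* (a) Classes of odd degree are unstable by [MW], so the theorem gives the lower bound. The cohomological dimension of $\Gamma_{g,1}$ is $4g-2$ [Ha2], and the homology of $\Gamma_{6g-2,1}$ is stable up to that degree [Bo]. This gives the upper bound.

(b) Write $d=2k-1$, so that $k\le g\le2k-1$. The nonzero map $H_d(\Gamma_{k,1})\to H_d(\Gamma_{2k-1,1})$ factors through $H_d(\Gamma_{g,1})$. ∎

### 3.1. Hodge integrals as residues

Let $g\ge2$. For a class $Z$ on $\overline{\mathcal M}_{g,1}$, put
$$\epsilon(Z)=\int_{\overline{\mathcal M}_{g,1}}Z\,\lambda_g\lambda_{g-1}.$$
This depends only on the restriction of $Z$ to $\mathcal M_{g,1}$. Indeed, a class restricting to zero is a sum of pushforwards from the normalized boundary divisors [De, 8.2.8], and $\lambda_g\lambda_{g-1}$ vanishes on these [Fa].

We use the following formula, conjectured by Faber; see [GP], and [LX, BS] for direct proofs. There is a constant $c_g\ne0$ such that, for $d_i\ge1$ with $\sum d_i=g-2+n$,
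$$\int_{\overline{\mathcal M}_{g,n}}\psi_1^{d_1}\cdots\psi_n^{d_n}\,\lambda_g\lambda_{g-1}=c_g\,\frac{(2g+n-3)!}{(2g-2)!\,\prod_i(2d_i-1)!!}.\tag{3.3}$$
The formula also holds when $d_1=0$ and all other $d_i\ge2$. This follows from the string equation, since then $\sum_{i>1}(2d_i-1)=2g+n-3$.

**Lemma 3.4.** *For power series $F$ and $C$ with $F(0)=1$,*
$$\epsilon\big(K_F\,C(\psi)\big)=c_g\operatorname{Res}_{\zeta=0}\hat F^{\,1-2g}\,d\hat C.$$

*Proof.* Let $q_n\colon\overline{\mathcal M}_{g,1+n}\to\overline{\mathcal M}_{g,1}$ be the forgetful map. The standard formula for pushforwards of $\psi$ classes [AC] can be written as
$$K_F\,C(\psi)=\sum_{n\ge0}\frac1{n!}\,q_{n*}\Big(C(\psi_1)\prod_{i=2}^{n+1}\psi_i\big(1-F(\psi_i)\big)\Big).$$
By (3.3), its image under $\epsilon$ is $c_g$ times the coefficient of $\zeta^{2g-2}$ in
$$\hat C'(\zeta)\sum_{n\ge0}\binom{2g-2+n}n\Big(1-\frac{\hat F}\zeta\Big)^n=\hat C'(\zeta)\Big(\frac{\hat F}\zeta\Big)^{1-2g}.\qquad∎$$

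### 3.2. Detecting the odd classes

*Proof of Theorem 3.1.* For $g=1$, the map is the identity of $H_1(\Gamma_{1,1})=\mathbb Q$. Let $g\ge2$, and apply Proposition 2.5 with $k=g$ and $G=2g-1$. By Lemmas 2.2 and 3.4,
$$\epsilon(Y_{g-1})=c_g\operatorname{Res}_{y=0}\,y^{1-2g}\,d\Big(\frac y{1-y^2}\Big)=(2g-1)\,c_g\ne0.$$
Hence $\pi_!(s^*\xi_g)\ne0$. So $s^*$ is nonzero in degree $2g-1$, and so is its transpose $s_*$. ∎

## 4. The rank of the stabilization maps

Let $\mathsf p(a)$ denote the number of partitions of $a$.

**Theorem 4.1.** *Let $g<G$ and $a\ge2$, and let $d$ be an odd number with*
$$G+2a\le d\le2g-8a-3.$$
*Then the map*
$$s_*\colon\bigoplus_{i=0}^{4a}H_{d+2i}(\Gamma_{g,1})\to\bigoplus_{i=0}^{4a}H_{d+2i}(\Gamma_{G,1})$$
*has rank at least $\mathsf p(a)-1$.*

Since $\log\mathsf p(a)$ grows like a positive multiple of $\sqrt a$, taking $a$ to be a small multiple of $g$ gives the following.

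**Corollary 4.2.** *Let $1<\rho<\alpha<\beta\le2$. There is $c>0$ such that, for large $g$, the map $H_*(\Gamma_{g,1})\to H_*(\Gamma_{\lfloor\rho g\rfloor,1})$ has total rank at least $e^{c\sqrt g}$ in the odd degrees between $\alpha g$ and $\beta g$.*

To prove the theorem, we evaluate $Y$ against all polynomials in the $\kappa_r$ of small weight. Introduce variables $t_r$ of weight $r$, and define $h_j$ by
$$h(z)=\sum_{j\ge0}h_jz^j=\exp\Big(\sum_{r\ge1}t_rz^r\Big).$$
Define positive numbers $m_j$ and a power series $u$ by
$$m_0=1,\qquad\frac{m_{j+1}}{m_j}=\frac{4j+2}{(4j+3)(4j+5)},\qquad u=\sum_{j\ge0}m_jh_j.\tag{4.3}$$
For a polynomial $P$ in the $\kappa_r$, let $P(\partial)$ be the operator obtained by replacing $\kappa_r$ with $\partial_r=\partial/\partial t_r$.

**Proposition 4.4.** *If $g\ge2$ and $P$ is homogeneous of weight $w<g/2$, then*
$$\epsilon(Y_{g-1-w}\,P)=(-1)^w(2g-1)\,c_g\,\big(P(\partial)\,u^{-2g}\big)\big|_{t=0}.$$

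*Proof.* We have $K\exp(-\sum t_r\kappa_r)=K_{Ah}$. By (1.1) and (2.1), $\widehat{Ah}=\sum h_jy_j$, where
$$y_0=y,\qquad dy_j=y_{j-1}\,(y-y^3)\,dy,\qquad y_j(0)=0.$$
Thus $y_j$ is an odd polynomial in $y$ of degree $4j+1$, and $y_j'(1)=0$ for $j\ge1$. The formula for an iterated integral gives
$$y_j(1)=\frac1{4^j\,j!}\int_0^1(1-y^2)^{2j}\,dy=m_j.$$

Let $f(y)$ be the part of $(\sum h_jy_j)^{1-2g}$ of weight $w$ in the $t_r$. By Lemma 3.4, the part of weight $w$ of $\epsilon\big(Y\exp(-\sum t_r\kappa_r)\big)$ is
$$c_g\operatorname{Res}_{y=0}\,f(y)\,d\Big(\frac y{1-y^2}\Big).\tag{4.5}$$
Here $f$ is an odd Laurent polynomial of degree at most $4w+1-2g<0$. So the form in (4.5) is regular at infinity. Its only other poles are at $y=\pm1$, and both have residue $f'(1)/2$. Hence (4.5) equals $-c_gf'(1)$.

Finally, the derivative of $(\sum h_jy_j)^{1-2g}$ at $y=1$ is $(1-2g)u^{-2g}$. So (4.5) is the part of weight $w$ of $(2g-1)c_g\,u^{-2g}$. Applying $P(\partial)$ gives the result. ∎

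*Proof of Theorem 4.1.* Put $N=g-(d+1)/2-4a$, so that $N\ge1$. For $N\le b\le N+4a$, put $k(b)=g-a-b$. Then
$$2k(b)-1\ge d-2a\ge G>g.$$
In particular, Proposition 2.5 provides classes $\xi_{k(b)}$, and $a+b<g/2$.

Consider the space of polynomials $P$ of weight $a$ for which $P(\partial)u^{-2g}$ has zero constant term. It has dimension at least $\mathsf p(a)-1$. We send such a $P$ to the tuple of classes
$$s^*(\xi_{k(b)}\,P)\in H^{2(g-b)-1}(\Gamma_{g,1}),\qquad N\le b\le N+4a.$$
Their degrees are $d,d+2,\dots,d+8a$, and they lie in the image of $s^*$. So it suffices to show that this linear map is injective.

Suppose that all these classes vanish. By the projection formula, $Y_{k(b)-1}P=0$ on $\mathcal M_{g,1}$. Hence $\epsilon(Y_{k(b)-1}PQ)=0$ for every $Q$ of weight $b$. By Proposition 4.4, the series $P(\partial)u^{-2g}$ has no monomial of weight between $N$ and $N+4a$. Lemma 4.6 below then shows that $P=0$. ∎

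**Lemma 4.6.** *Let $P\ne0$ be homogeneous of weight $a\ge2$, and suppose that $P(\partial)u^{-2g}$ has zero constant term. Then, for every $N\ge1$, this series contains a monomial of weight between $N$ and $N+4a$.*

*Proof.* Put $u_i=\sum_jm_{i+j}h_j$ and $v_i=u_i/u$. Then $u_0=u$ and $\partial_lu_i=u_{i+l}$. Hence
$$\partial_{i_1}\cdots\partial_{i_n}u^{-2g}=u^{-2g}\Big((-2g)(-2g-1)\cdots(-2g-n+1)\,v_{i_1}\cdots v_{i_n}+\cdots\Big),$$
where the omitted monomials in the $v_i$ have fewer factors and the same sum of indices. It follows that
$$P(\partial)u^{-2g}=u^{-2g}\,v_1^a\,R(r_2,\dots,r_a),\qquad r_i=\frac{v_i}{v_1^i}-\frac{m_i}{m_1^i}.$$
Here $R$ is a nonzero polynomial whose monomials have weight $\le a$, when $r_i$ is given weight $i$. The series $r_i$ have zero constant term, and $u^{-2g}v_1^a$ is a unit. So $R$ has zero constant term.

Let $L_i=\sum_{j\ge1}L_i(j)\,t_j$ be the linear part of $r_i$. Then
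$$L_i(j)=\frac{m_i}{m_1^i}\Big(\frac{m_{i+j}}{m_i}-i\,\frac{m_{1+j}}{m_1}+(i-1)\,m_j\Big),$$
and this expression vanishes at $j=0$. By (4.3), for $i\le n$ the ratio $m_{i+j}/m_j$ is a rational function of $j$, bounded at infinity, with denominator dividing
$$\prod_{l=0}^{n-1}(4j+4l+3)(4j+4l+5).$$
It has a pole at $j=-n-\frac14$ if and only if $i=n$. Therefore a nontrivial linear combination of $L_2(j),\dots,L_n(j)$ vanishes for at most $2n$ integers $j\ge0$, one of which is $0$. This has two consequences.

(i) The vectors $(L_2(j),\dots,L_a(j))$ with $N\le j\le N+2a$ span $\mathbb Q^{a-1}$.

(ii) If $S$ is a nonzero polynomial whose monomials have weight $\le a$, then $S(L_2,\dots,L_a)$ contains a monomial of weight $\le2a$ in the $t_j$.

To see (ii), subtract from each $L_i$ a combination of the earlier ones, so that the resulting forms $L_i'$ begin with distinct variables $t_{j(i)}$. By the bound on the number of zeros, $j(i)\le2i$. Written in terms of the $L_i'$, the polynomial $S$ still has monomials of weight $\le a$. These have distinct leading terms in the lexicographic order with $t_1>t_2>\cdots$, and each leading term has weight $\le2a$. This proves (ii).

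Now let $R_0$ be the nonzero homogeneous part of $R$ of lowest ordinary degree. Up to a nonzero scalar, $R_0(L_2,\dots,L_a)$ is the part of $P(\partial)u^{-2g}$ of that ordinary degree. Since $R_0$ is not constant, (i) gives an index $j$ with $N\le j\le N+2a$ for which
$$S=\sum_iL_i(j)\,\frac{\partial R_0}{\partial r_i}\ne0.$$
We have $\partial_jR_0(L_2,\dots,L_a)=S(L_2,\dots,L_a)$. By (ii), $R_0(L_2,\dots,L_a)$ contains a monomial of weight between $j$ and $j+2a$, as required. ∎

## 5. Examples and further comments

### 5.1. Examples

**Example 5.1.** The formulas (2.8) and (2.10) can be tested in genus two. Take $G=2$ and $g=1$. The class $\Omega(1)=\Omega(x^2)+\Omega(1-x^2)$ is pulled back from $\overline{\mathcal M}_2$, where the shifted Witten class has complex degree at most $1/2$. So its component in $H^2$ must vanish.

We have $K=1-\frac34\kappa_1+\cdots$, $X_0=-\frac34$ and $Y_0=1$. Hence that component is
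$$-\tfrac{15}4\,\kappa_1+\tfrac{21}4\,[\vec D].$$
This agrees with Mumford's relation $\kappa_1=\frac15\delta_0+\frac75\delta_1$ on $\overline{\mathcal M}_2$.

**Example 5.2.** The first nontrivial case of Theorem 3.1 says that $H_3(\Gamma_{2,1})\to H_3(\Gamma_{3,1})$ is nonzero. The relevant tautological class is
$$Y_1=\tfrac34\,(5\psi-\kappa_1).$$

In general, the image of $\pi_!$ is annihilated by $\psi$. So Proposition 2.5 also gives the relations $\psi\,Y_{k-1}=0$ on $\mathcal M_{g,1}$ for $g<2k-1$.

### 5.2. On the sharpness of the bounds

Corollary 3.2 determines the order of growth of $\ell(g)$, but not the constant. We do not know whether, for all $g$, the classes of Theorem 3.1 die in genus $2g$. By the stable range, they do so by genus $3g$. Likewise, the lowest degree of a nonzero unstable class of $\Gamma_{g,1}$ lies above $(2g-2)/3$ and is at most $g+1$, and we have not located it more precisely.

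The boundary component is essential to the argument. The two relations in (2.8) have the same interior term only after $\psi$ has been set to zero, and we make no claim about the odd cohomology of $\mathcal M_g$ itself.
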